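\documentclass[11pt]{article}

\usepackage{amsmath,amsfonts,amsthm,amssymb,url,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\bbB}{\mathbb{B}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\Gam}{\Gamma}
\newcommand{\Del}{\Delta}
\newcommand{\Lam}{\Lambda}
\newcommand{\Om}{\Omega}
\newcommand{\gam}{\gamma}
\newcommand{\lam}{\lambda}
\newcommand{\sig}{\sigma}
\newcommand{\om}{\omega}
\newcommand{\bs}{\backslash}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\Qst}{Q_{\mathrm{st}}}
\DeclareMathOperator{\PU}{PU}
\DeclareMathOperator{\SU}{SU}
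\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\PB}{PB}
\DeclareMathOperator{\diag}{diag}

\title{One-cusped complex hyperbolic $3$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
This paper constructs complex hyperbolic $3$-manifolds with exactly one cusp, one of volume $8640\pi^3 d$ for every $d \ge 1$. Each is the complement of a single abelian surface in its smooth toroidal compactification. They appear to be the first one-cusped locally symmetric manifolds of negative curvature in real dimension greater than four. In complex dimension two, the same method gives nonarithmetic one-cusped manifolds. It also shows that a $3$-dimensional nilmanifold geometrically bounds a complex hyperbolic manifold whose fundamental group lifts to $\SU(2,1)$ if and only if its Euler number is divisible by $12$.
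\end{abstract}

\section{Introduction}\label{sec:Intro}

The main theorem and its history are in \S\ref{ssec:Main}. A sharper statement and the idea of the proof follow in \S\ref{ssec:Tech}, and \S\ref{ssec:Bound} turns to geometric bounding.

\subsection{The main result and earlier work}\label{ssec:Main}

In this paper a complex hyperbolic $n$-manifold is the quotient of the unit ball $\bbB^n$ by a torsion-free lattice in $\PU(n,1)$, with holomorphic sectional curvature $-1$. The main result is that such a manifold can have a single cusp when $n = 3$.

\begin{thm}\label{thm:Main}
For every $d \ge 1$ there is a one-cusped complex hyperbolic $3$-manifold of volume $8640\pi^3 d$.
\end{thm}

One-cusped real hyperbolic manifolds of dimension two and three are classical, and Kolpakov and Martelli built the first ones of dimension four \cite{KM}. Deraux found one-cusped complex hyperbolic $2$-manifolds by a computer search inside an arithmetic lattice \cite{Deraux}. Deraux and Stover then gave a construction by hand, starting from a product-quotient surface, that realizes the volume $16\pi^2 d$ for every odd $d$ \cite[Thm.\ 1.1]{DS}. They record that no one-cusped locally symmetric manifold of negative curvature was known in real dimension above four; see also \cite[\S 1]{PS}. There is good reason for this scarcity, as Stover proved that arithmetic examples cannot exist once the dimension is large enough \cite{Stover}. The manifolds in Theorem \ref{thm:Main} have real dimension six.

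The method also gives new examples in complex dimension two. The first part of the next theorem extends \cite[Thm.\ 1.1]{DS}, and the second seems to provide the first nonarithmetic examples.

\begin{thm}\label{thm:Surfaces}
Let $d \ge 1$.
\begin{enumerate}
\item If $d \not\equiv \pm 2 \pmod{12}$, there is a one-cusped complex hyperbolic $2$-manifold of volume $16\pi^2 d$.
\item There is a nonarithmetic one-cusped complex hyperbolic $2$-manifold of volume $4224\pi^2 d$.
\end{enumerate}
\end{thm}

\subsection{The technical statement}\label{ssec:Tech}

Theorem \ref{thm:Main} follows by Chern--Gauss--Bonnet from the next result.

\begin{thm}\label{thm:Tech}
For every $d \ge 1$ there is a torsion-free lattice $\Lam_d < \PU(3,1)$, commensurable with the Deligne--Mostow lattice of weights $(\frac13,\frac13,\frac13,\frac13,\frac16,\frac12)$, such that $\Lam_d \bs \bbB^3$ has one cusp and Euler characteristic $-3240d$. Its cusp group is unipotent, so $\Lam_d \bs \bbB^3$ has a smooth toroidal compactification whose boundary is one abelian surface.
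\end{thm}

The proof, which needs no computer, occupies \S\ref{sec:Construction} and \S\ref{sec:Proof}. The difficulty is that a finite quotient that detects the torsion of a lattice usually has a kernel with many cusps. Suppose, however, that the lattice also has a homomorphism to $\bbZ^2$ that is surjective on the cusp group. An abelian quotient of rank two that detects the torsion can then be added to a finite quotient of $\bbZ^2$, and the kernel of the sum is torsion-free with one cusp (Lemma \ref{lem:Twist}). Most of the work goes into finding a three-dimensional lattice whose torsion is detected by so small a group.

\begin{rem}
Composing a symmetry with a translation to make it act freely is the classical construction of bielliptic surfaces, which Di Cerbo and Stover used for ball quotients \cite{DiCS}. Homomorphisms to free abelian groups are used in \cite{Deraux} and \cite[\S 4]{DS} to enlarge a given one-cusped manifold. Here they also serve to remove torsion. The homomorphism in \S\ref{sec:Construction} comes from the modular curve of level six, in the spirit of Livn\'e's ball quotients built from elliptic modular surfaces \cite{Livne}.
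\end{rem}

\subsection{Bounding nilmanifolds}\label{ssec:Bound}

In analogy with the flat case studied by Long and Reid \cite{LR}, a $3$-dimensional nilmanifold \emph{bounds geometrically} if it is the cusp cross-section of a one-cusped complex hyperbolic $2$-manifold. Deraux and Stover showed that its Euler number must then be divisible by $4$, realized the odd multiples of $12$, and asked about the remaining multiples of $4$ \cite[\S 1.3]{DS}. The following theorem realizes all multiples of $12$ and settles the problem for lattices in $\SU(2,1)$.

\begin{thm}\label{thm:Bound}
The nilmanifold of Euler number $n \ge 1$ is the cusp cross-section of a one-cusped manifold $\Lam \bs \bbB^2$ such that $\Lam$ lifts to $\SU(2,1)$ if and only if $12$ divides $n$.
\end{thm}

Theorems \ref{thm:Surfaces} and \ref{thm:Bound} are proved in \S\ref{sec:Surfaces}.

\begin{rem}
Three natural questions are not answered here. They are whether one-cusped manifolds exist in complex dimension at least four, whether the volumes excluded in Theorem \ref{thm:Surfaces}(1) occur, and whether an Euler number $n \equiv \pm 4 \pmod{12}$ is realized by a lattice that does not lift to $\SU(2,1)$.
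\end{rem}

\section{Background}\label{sec:Background}

This section collects the three tools used later. Throughout, $\om = e^{2\pi i/3}$. See \cite{FM} for the facts about braid groups and mapping class groups.

\subsection{Cusps of finite covers}

For a lattice $\Gam < \PU(n,1)$, let $e(\Gam)$ be the orbifold Euler characteristic of $\Gam \bs \bbB^n$. The volume is $(4\pi)^n |e(\Gam)| / (n+1)!$. A \emph{cusp group} is the stabilizer in $\Gam$ of a parabolic fixed point. If $\Gam$ is torsion-free with unipotent cusp groups, then $\Gam \bs \bbB^n$ has a smooth toroidal compactification with one abelian variety for each cusp \cite{AMRT, Mok}.

Suppose that $\Gam$ has one cusp, with cusp group $P$. The cusps of a finite index subgroup $\Lam$ correspond to the orbits of $P$ on $\Gam/\Lam$. Thus \emph{$\Lam$ has one cusp if and only if $P$ is transitive on $\Gam/\Lam$}.

\begin{lem}\label{lem:Twist}
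Let $\Gam$ be a lattice with one cusp and cusp group $P$, and let $F$ be a finite abelian group generated by two elements. Suppose there are homomorphisms $\eta : \Gam \to \bbZ^2$ and $\sig : \Gam \to F$ such that
\begin{enumerate}
\item $\eta(P) = \bbZ^2$ and $\sig(P) = 0$;
\item $\sig(\gam) \neq 0$ for every $\gam \in \Gam$ of prime order.
\end{enumerate}
Then for every $d \ge 1$ there is a torsion-free subgroup $\Lam_d < \Gam$ of index $d|F|$ with one cusp. It contains $P \cap \ker \eta$, and the restriction of $\sig$ to $\Lam_d$ factors through $\eta$.
\end{lem}

\begin{proof}
Embed $F = \bbZ/k \times \bbZ/l$ in $F' = \bbZ/kd \times \bbZ/l$, and choose a surjection $\pi : \bbZ^2 \to F'$. Let $\Lam_d$ be the kernel of $\phi = \pi \circ \eta + \sig$. On $P$ the map $\phi$ equals $\pi \circ \eta$, which is onto, so $\Lam_d$ has index $|F'|$ and one cusp. If $\gam$ has prime order, then $\eta(\gam) = 0$ and so $\phi(\gam) = \sig(\gam) \neq 0$. Hence $\Lam_d$ is torsion-free. The last two assertions are clear from the formula for $\phi$.
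\end{proof}

When $n = 2$, a unipotent cusp group has infinite cyclic center $\langle m \rangle$, and its \emph{Euler number} is the index of the commutator subgroup in the center. This is the Euler number of the cusp cross-section, and its negative is the self-intersection of the boundary curve. Passing to a subgroup of index $N$ that meets the center in $\langle m^k \rangle$ multiplies the Euler number by $N/k^2$.

\subsection{Deligne--Mostow lattices}

Let $\mu_1, \dots, \mu_{n+3} \in (0,1)$ have sum $2$. Let $Q$ be the moduli space of $n+3$ distinct ordered points on $\bbP^1$, and give the $i$th point weight $\mu_i$. Let $\Qst \supset Q$ be the moduli space in which points of total weight less than $1$ may coincide.

\begin{thm}[Deligne--Mostow {\cite[\S\S 10--11]{DM}}]\label{thm:DM}
Suppose that $k_{ij} = (1 - \mu_i - \mu_j)^{-1}$ is an integer whenever $\mu_i + \mu_j < 1$. Then $\Qst \cong \Gam_\mu \bs \bbB^n$ for a lattice $\Gam_\mu < \PU(n,1)$. The quotient map is unramified over $Q$ and has ramification index $k_{ij}$ over the divisor where the $i$th and $j$th points collide. The cusps correspond to the partitions of the points into two sets of weight $1$.
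\end{thm}

The group $\pi_1(Q)$ is the pure mapping class group of the marked sphere, and a meridian of the divisor above is a Dehn twist about a curve enclosing the two points. Since the ball is simply connected, $\Gam_\mu$ is the quotient of $\pi_1(Q)$ by the $k_{ij}$th powers of these twists. A cusp group is the image of the stabilizer of a curve separating the two sets of weight $1$. Permutations of points of equal weight lift to automorphisms of the ball.

Elements of $\pi_1(Q)$ and their images in a lattice will have the same names. Suppose that a rational function on a quotient of the ball pulls back to a function whose divisor is divisible by $k$. It then has a meromorphic $k$th root on the ball. The action on this root is a homomorphism from the lattice to $\bbZ/k$, which sends the meridian of a divisor to the order of the function along it.

\subsection{An affine action of the braid group}

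Let $\beta_1, \beta_2, \beta_3$ be the standard generators of the braid group $\Br_4$, whose center $Z$ is generated by $(\beta_1\beta_2\beta_3)^4$. The quotient $\Br_4/Z$ is the mapping class group of a sphere with four marked points that may be permuted and a fifth that is fixed. Let $\PB_3 < \langle \beta_1, \beta_2 \rangle$ be the pure braid group on the first three strands. Define affine maps of $\bbZ^2$ by
\begin{align*}
\Psi(\beta_1)(v_1,v_2) &= (v_1 + v_2,\ v_2), \\
\Psi(\beta_2)(v_1,v_2) &= (v_1,\ v_2 - v_1), \\
\Psi(\beta_3)(v_1,v_2) &= (v_1 + v_2 + 1,\ v_2).
\end{align*}
This is a form of the reduced Burau representation at $-1$. Write $\lam$ for the linear part of $\Psi$ and $\psi$ for the reduction of $\Psi$ modulo $3$. Set $T = \Psi(\beta_1)$, and let $\Del(N) < \SL_2(\bbZ)$ be the principal congruence subgroup of level $N$.

\begin{lem}\label{lem:Braid}
The formulas above define a homomorphism $\Psi : \Br_4/Z \to \bbZ^2 \rtimes \SL_2(\bbZ)$ with the following properties.
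\begin{enumerate}
\item A twist about a curve enclosing two of the four points is conjugate to $\beta_1^2$. If $S_j(v_1,v_2) = (v_1 - v_2 - j,\ v_2)$ on $\bbF_3^2$, then $\psi(\beta_1^2) = S_0$ and $\psi(\beta_3^2) = S_1$.
\item A twist about a curve enclosing one of the four points and the fifth is conjugate to $(\beta_1\beta_2)^3$, and $\Psi((\beta_1\beta_2)^3) = -I$.
\item Every element of order two has linear part $-I$.
\item $\Psi(\PB_3) = \Del(2)$, and any element that permutes the four points by an element of the Klein four-group has linear part in $\Del(2)$.
\end{enumerate}
\end{lem}

\begin{proof}
The maps $\Psi(\beta_1), \Psi(\beta_2)$ are the usual generators of $\SL_2(\bbZ)$ satisfying the braid relation. Translation by $(0,-1)$ commutes with $\Psi(\beta_2)$ and conjugates $\Psi(\beta_1)$ to $\Psi(\beta_3)$, and these last two maps commute. Thus the relations of $\Br_4$ hold. The linear part of $\Psi(\beta_1\beta_2\beta_3)$ is a rotation of order four, so the affine map has order four and $Z$ is killed.

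Parts (1) and (2) are direct calculations, since the curve in (2) also encloses the other three points. Every torsion element of $\Br_4/Z$ is conjugate to a power of $\beta_1\beta_2\beta_3$ or of $\beta_1^2\beta_2\beta_3$, which have orders four and three. An involution is therefore conjugate to $(\beta_1\beta_2\beta_3)^2$, giving (3). Finally, $\lam$ modulo $2$ is the permutation action followed by the quotient map from the symmetric group on four letters onto $\SL_2(\bbF_2)$. Its restriction to $\langle \beta_1, \beta_2 \rangle$ has kernel $\PB_3$, and (4) follows.
\end{proof}

Let $\calN$ be the normal closure of $T^6$ in $\SL_2(\bbZ)$. It is the subgroup of $\Del(6)$ generated by the parabolic elements. The compact modular curve of level six has genus one, so
\begin{equation}\label{eq:Level6}
\Del(6)/\calN \cong \bbZ^2, \qquad \Del(2)/\Del(6) \cong \SL_2(\bbF_3).
\end{equation}

\section{Construction of the three-dimensional lattice}\label{sec:Construction}

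This section builds a lattice $\Gam_3 < \PU(3,1)$ to which Lemma \ref{lem:Twist} applies. The starting point, described in \S\ref{ssec:D4}, is a lattice $\Gam_0$ with sixteen cusps and only $3$-torsion. It is enlarged in \S\ref{ssec:OneCusp} to a lattice $\Gam_1$ with one cusp. A subgroup $\Gam_2 < \Gam_1$ of index $24$ that maps onto $\bbZ^2$ is defined in \S\ref{ssec:Affine}, and $\Gam_3 < \Gam_2$ is the subgroup of index $27$ defined in \S\ref{ssec:Cubic}. The remaining torsion is detected in \S\ref{ssec:Torsion}.

\subsection{The $D_4$ arrangement}\label{ssec:D4}

Take points $x_1, \dots, x_4$ of weight $\frac13$, a point $y$ of weight $\frac16$, and a point $z$ of weight $\frac12$. Theorem \ref{thm:DM} applies, with ramification indices
\[
3 \text{ for } x_i = x_j, \qquad 2 \text{ for } x_i = y, \qquad 6 \text{ for } x_i = z, \qquad 3 \text{ for } y = z.
\]
Let $\wh{\Gam} > \Gam_\mu$ be the lattice formed by all lifts of permutations of the $x_i$. It is the quotient, by the same powers of Dehn twists, of the group $\calM$ of mapping classes that fix $y$ and $z$ and may permute the $x_i$. Viewing $z$ as the point at infinity and $y$ as a fifth strand, $\calM$ is generated by the half-twists $\beta_1, \beta_2, \beta_3$ and the twist $a = \beta_4^2$ about $\{x_4, y\}$.

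Normalize $y = 0$ and $z = \infty$, so that a configuration in which $z$ is alone is a point $[x_1 : \dots : x_4]$ of $\bbP^3$. The space $\Qst$ is obtained by blowing up the four coordinate points and $[1:1:1:1]$, and then removing the proper transforms of the four lines $x_i = x_j = x_k$. The exceptional divisors are the loci $x_i = z$ and $y = z$, respectively.

Now substitute $x_i = t_i^2$. Blow up $\bbP^3$, with coordinates $t_i$, at the four coordinate points and the eight points $[\pm 1 : \pm 1 : \pm 1 : \pm 1]$. Let $Y$ be the complement of the proper transforms of the sixteen lines $\pm t_i = \pm t_j = \pm t_k$. The map $Y \to \Qst$ is the quotient by sign changes, since in the standard charts over a coordinate point it again squares each coordinate. It has ramification index two over $x_i = y$ and $x_i = z$, and is unramified elsewhere. Therefore
\[
Y = \Gam_0 \bs \bbB^3
\]
for a normal subgroup $\Gam_0$ of $\wh{\Gam}$, and $W = \wh{\Gam}/\Gam_0$ is the group of signed permutation matrices modulo $\pm I$. In $W$, the element $\beta_i$ becomes the reflection in one of the planes $t_i = \pm t_{i+1}$, and $a$ changes the sign of $t_4$.

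The map $\bbB^3 \to Y$ has ramification index three over the twelve planes $t_i = \pm t_j$ and over the twelve exceptional divisors, and is otherwise unramified. These planes form the $D_4$ arrangement, so $\Gam_0$ is also among the lattices of Couwenberg, Heckman, and Looijenga \cite{CHL}.

Three planes pass through $[1:1:0:0]$, where $x_1 = x_2$ and $x_3 = x_4 = y$. The element $a$ fixes this point and exchanges the planes $t_3 = \pm t_4$. Thus the meridians of the three planes there are
\[
r_1 = \beta_1^2, \qquad r_2 = \beta_3^2, \qquad r_3 = a \beta_3^2 a^{-1}.
\]
Let $R < \Gam_0$ be the group they generate.

\begin{lem}\label{lem:Gam0}
Every nontrivial torsion element of $\Gam_0$ has order three. It can be written as $sr$, where $s$ is a power of a meridian of an exceptional divisor and $r$ is conjugate in $\wh{\Gam}$ to an element of $R$. Moreover, $e(\Gam_0) = -20/9$.
\end{lem}

\begin{proof}
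The arrangement has sixteen triple lines, which were removed, and eighteen double lines. Its zero-dimensional intersections are the twelve points that were blown up and the twelve points in the $W$-orbit of $[1:1:0:0]$, each of which lies on exactly three planes. On an exceptional divisor the planes cut out the six lines through four points, and those four points were removed. Hence the branch divisor in $Y$ has normal crossings. The stabilizer of a point lying over $k$ of its components is therefore $(\bbZ/3)^k$, generated by their meridians.

The exceptional divisors are pairwise disjoint. Every plane and every double line is irreducible and contains a point in the $W$-orbit of $[1:1:0:0]$, so the group generated by the meridians of the planes through any point of $Y$ is conjugate in $\wh{\Gam}$ into $R$. This proves the claims about torsion.

For $e(\Gam_0)$, stratify $Y$ by the number $k$ of branch components through a point. The open stratum has Euler characteristic $(1-3)(1-3)(1-5) = -16$, as $D_4$ has exponents $1,3,3,5$. For $k = 1$ each plane contributes $4$ and each exceptional divisor contributes $2$. For $k = 2$ each of the $18$ double lines contributes $-2$, and each of the $72$ lines in the exceptional divisors contributes $-1$. There are $12 + 36$ points with $k = 3$. Thus
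\[
e(\Gam_0) = -16 + \frac{72}{3} - \frac{108}{9} + \frac{48}{27} = -\frac{20}{9}. \qedhere
\]
\end{proof}

\subsection{A lattice with one cusp}\label{ssec:OneCusp}

Let $G < W$ be generated by the double transpositions and the changes of an even number of signs. Then $G \cong (\bbZ/2)^4$. Define $\Gam_1$ to be the preimage of $G$ in $\wh{\Gam}$.

Let $b$ and $c$ be twists about $\{x_4, z\}$ and $\{y, z\}$, chosen so that $a, b, c$ are supported outside the standard curve enclosing $x_1, x_2, x_3$ and satisfy the lantern relation $abc = (\beta_1\beta_2)^3$. Set
\[
s_1 = b^2, \qquad s_2 = c, \qquad s_3 = aca^{-1}.
\]
These are meridians in $\Gam_0$ of the exceptional divisors over the three points
\begin{equation}\label{eq:ThreePoints}
[0:0:0:1], \qquad [1:1:1:1], \qquad [1:1:1:-1]
\end{equation}
of the line $t_1 = t_2 = t_3$. They commute with $\PB_3$.

\begin{lem}\label{lem:Gam1}
The lattice $\Gam_1$ has one cusp. Its cusp group $P$ lies in $\Gam_0$ and is generated by $\PB_3, s_1, s_2, s_3$.
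\end{lem}

\begin{proof}
The cusps of $\Gam_0$ correspond to the sixteen removed lines, which are disjoint after blowing up. A line is specified by the omitted index and a choice of three signs up to an overall sign, so $G$ permutes the lines simply transitively. Hence $\Gam_1$ has one cusp, and $P$ is the cusp group of $\Gam_0$ at $t_1 = t_2 = t_3$.

The corresponding cusp group of $\Gam_\mu$ is generated by $\PB_3, a, b, c$. Here $a$ and $b$ map to the same involution in $W$, while $c$ and $\PB_3$ map trivially. So $P$ is generated by $\PB_3$, $c$, $aca^{-1}$, $ab$, and $ba = a(ab)a^{-1}$, using $a^2 = 1$. The lantern relation makes the last two generators redundant.
\end{proof}

\subsection{Two affine actions}\label{ssec:Affine}

Forgetting $z$ or forgetting $y$ gives a homomorphism $\calM \to \Br_4/Z$ that sends $\beta_i$ to $\beta_i$. Composing with $\Psi$ gives maps $\Psi_y$ and $\Psi_z$, where the subscript is the point that is \emph{kept}. Lemma \ref{lem:Braid} shows that
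\begin{equation}\label{eq:abc}
\Psi_y(a) = \Psi_z(b) = -I, \qquad \Psi_z(a) = \Psi_y(b) = \Psi_y(c) = \Psi_z(c) = I.
\end{equation}
The kernel of $\calM \to \wh{\Gam}$ is normally generated by $\beta_1^6, a^2, b^6, c^3$. Consequently the reductions modulo $3$ and the linear parts descend to homomorphisms
\[
\psi_y, \psi_z : \wh{\Gam} \to \bbF_3^2 \rtimes \SL_2(\bbF_3), \qquad \lam_y, \lam_z : \wh{\Gam} \to \SL_2(\bbZ)/\calN.
\]

\begin{lem}\label{lem:Affine}
These homomorphisms have the following properties.
\begin{enumerate}
\item $\lam_y(\gam) = \pm \lam_z(\gam)$ for all $\gam \in \wh{\Gam}$, and $\lam_y = \lam_z$ on $\Gam_1$.
\item All four kill the meridians in $\Gam_0$ of the exceptional divisors.
\item $\psi_y(P)$ and $\psi_z(P)$ consist of linear maps, and $\lam_y(P) = \lam_y(\Gam_1) = \Del(2)/\calN$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\varepsilon : W \to \{\pm 1\}$ be the product of the signs in a signed permutation matrix. Then $\varepsilon(\beta_i) = 1$ and $\varepsilon(a) = -1$, so $\lam_y = \varepsilon \lam_z$ holds on generators of $\wh{\Gam}$ by \eqref{eq:abc}. Since $\varepsilon$ is trivial on $G$, this proves (1). The meridians in (2) are conjugates of $b^2$ and $c$, so (2) also follows from \eqref{eq:abc}. Elements of $\Gam_1$ permute the $x_i$ by the Klein four-group, so (3) follows from (2), Lemma \ref{lem:Gam1}, and Lemma \ref{lem:Braid}(4).
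\end{proof}

Define $\Gam_2 = \Gam_1 \cap \lam_y^{-1}(\Del(6)/\calN)$ and $P_2 = P \cap \Gam_2$. By Lemma \ref{lem:Affine}(3) and \eqref{eq:Level6}, $\Gam_2$ has index $24$ in $\Gam_1$ and has one cusp, and $\lam_y$ restricts to a homomorphism
\[
\eta : \Gam_2 \to \bbZ^2 \quad \text{with} \quad \eta(P_2) = \bbZ^2.
\]
By Lemma \ref{lem:Affine}(1), both $\psi_y$ and $\psi_z$ send $\Gam_2$ to translations. This gives homomorphisms $\tau_y, \tau_z : \Gam_2 \to \bbF_3^2$, and they vanish on $P_2$.

\subsection{Three covers of degree three}\label{ssec:Cubic}

The maps defined so far do not see the meridians of the exceptional divisors. These are removed by a cover that is not normal. Set
\[
\ell_1 = t_1 - t_2, \qquad \ell_2 = t_1 + t_2, \qquad \ell_3 = t_3 - t_4, \qquad \ell_4 = t_3 + t_4,
\]
and consider the rational functions
\[
f_1 = \frac{\ell_1\ell_2}{\ell_3\ell_4}, \qquad f_2 = \frac{\ell_1\ell_3}{\ell_2\ell_4}, \qquad f_3 = \frac{\ell_1\ell_4}{\ell_2\ell_3}.
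\]
Their zeros and poles on $Y$ lie in the branch divisor, so $f_j$ has a cube root $g_j$ on $\bbB^3$. Let $\chi_j : \Gam_0 \to \bbZ/3$ be the associated homomorphism.

The group $G$ permutes the $\ell_i$, up to sign, by the Klein four-group. It therefore sends $f_j$ to $\pm f_j^{\pm 1}$, and $\Gam_1$ sends $g_j$ to functions of the form $\pm \om^k g_j^{\pm 1}$. Hence $\Gam_1$ acts on the three-element set
\[
\Om_j = \big\{ (\om^k g_j)^2 + (\om^k g_j)^{-2} \ :\ k \in \bbZ/3 \big\},
\]
and $\gam \in \Gam_0$ acts by adding $\chi_j(\gam)$ to $k$. Define $\Gam_3$ to be the stabilizer in $\Gam_2$ of a point of $\Om = \Om_1 \times \Om_2 \times \Om_3$, and set $P_3 = P \cap \Gam_3$. Note that every $\chi_j$ vanishes on $\Gam_3 \cap \Gam_0$.

\begin{lem}\label{lem:Gam3}
The lattice $\Gam_3$ has index $27$ in $\Gam_2$ and has one cusp, and $\eta(P_3) = \bbZ^2$. It contains no nontrivial power of a meridian of an exceptional divisor.
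\end{lem}

\begin{proof}
Exactly two of the $\ell_i$ vanish at each of the twelve points that were blown up. Along the corresponding exceptional divisor, one $f_j$ thus has order $\pm 2$ and the other two have order zero. This proves the last statement.

At the points \eqref{eq:ThreePoints} the vanishing pairs are $\{\ell_1,\ell_2\}$, $\{\ell_1,\ell_3\}$, and $\{\ell_1,\ell_4\}$. Therefore
\begin{equation}\label{eq:chi}
\chi_j(s_j) = 2, \qquad \chi_i(s_j) = 0 \quad (i \neq j),
\end{equation}
and $\langle s_1, s_2, s_3 \rangle$ is transitive on $\Om$. This group lies in $P_2 \cap \ker \eta$ by Lemma \ref{lem:Affine}(2). So $\Gam_3$ has index $27$ and one cusp, and $\eta(P_3) = \eta(P_2)$.
\end{proof}

\subsection{Detecting the torsion}\label{ssec:Torsion}

Since $\Gam_1/\Gam_0$ is a $2$-group, Lemma \ref{lem:Gam0} shows that an element of prime order in $\Gam_1$ is either an involution outside $\Gam_0$ or an element of order three in $\Gam_0$. The two cases are handled separately.

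Let $G_0 < G$ be the subgroup of order four whose nontrivial elements send $(t_1,t_2,t_3,t_4)$ to
\[
(-t_2, t_1, -t_4, t_3), \qquad (-t_3, t_4, t_1, -t_2), \qquad (-t_4, -t_3, t_2, t_1).
\]
These are the left multiplications by the quaternions $\mathbf{i}, \mathbf{j}, \mathbf{k}$. Let $\sig_2$ be the projection of $\Gam_1$ onto $G/G_0 \cong (\bbZ/2)^2$.

\begin{lem}\label{lem:Two}
If $\gam \in \Gam_2$ has order two, then $\sig_2(\gam) \neq 0$.
\end{lem}

\begin{proof}
Suppose instead that $\gam$ maps to $g \in G_0$, which is necessarily nontrivial. The fixed set of $g$ in $\bbP^3$ is a pair of lines without real points, so it avoids the points that were blown up. For the first element listed above, the lines are $t_2 = \pm \sqrt{-1}\, t_1$, $t_4 = \pm \sqrt{-1}\, t_3$, with matching signs. The other two cases are the same after renumbering and changing signs. At a general point of such a line, the $x_i$ are distinct, nonzero, and permuted by $x \mapsto -x$.

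Let $\wt{p} \in \bbB^3$ be fixed by $\gam$. Its image in $Y$ lies on one of the two lines, so there is a point $\wt{q}$ close to $\wt{p}$ that lies over a general point of that line. Some lift $\gam'$ of $g$ fixes $\wt{q}$. It is an involution, because $\wt{q}$ has trivial stabilizer in $\Gam_0$, and it fixes $\wt{p}$ by discreteness. The stabilizer of $\wt{p}$ in $\Gam_0$ has odd order, so $\gam$ and $\gam'$ generate Sylow $2$-subgroups of the stabilizer of $\wt{p}$ in $\langle \Gam_0, \gam \rangle$. Hence they are conjugate.

The point $\wt{q}$ lies over $Q$, so $\gam'$ is the image of the mapping class of the involution $x \mapsto -x$ of the marked sphere. This class still has order two after forgetting $z$, as it permutes the $x_i$ nontrivially. Lemma \ref{lem:Braid}(3) gives $\lam_y(\gam) = \lam_y(\gam') = -I$, contradicting $\gam \in \Gam_2$.
\end{proof}

Choose $J \in \GL_2(\bbF_3)$ with $J^2 = -I$, so that $J$ has no eigenvector in $\bbF_3^2$, and define
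\[
\sig_3 = \tau_y + J \tau_z : \Gam_2 \to \bbF_3^2.
\]

\begin{lem}\label{lem:Three}
If $\gam \in \Gam_3$ has order three, then $\sig_3(\gam) \neq 0$.
\end{lem}

\begin{proof}
Write $\gam = sr$ as in Lemma \ref{lem:Gam0}. Then $r \neq 1$ by Lemma \ref{lem:Gam3}, and $s$ is killed by $\psi_y$ and $\psi_z$. Write $r = h r_0 h^{-1}$ with $h \in \wh{\Gam}$ and $r_0 = r_1^i r_2^j r_3^k$, where $(i,j,k) \in \bbF_3^3$ is nonzero.

By Lemma \ref{lem:Braid}(1) and \eqref{eq:abc}, $\psi_y$ sends $r_1, r_2, r_3$ to $S_0, S_1, S_{-1}$, while $\psi_z$ sends them to $S_0, S_1, S_1$. Thus
\begin{align*}
\psi_y(r_0)(v_1,v_2) &= \big(v_1 - (i+j+k)v_2 - (j-k),\ v_2\big), \\
\psi_z(r_0)(v_1,v_2) &= \big(v_1 - (i+j+k)v_2 - (j+k),\ v_2\big).
\end{align*}
These are translations because $\gam \in \Gam_2$, so $i + j + k = 0$. It follows that $j - k$ and $j + k$ are not both zero. The two translation vectors for $r_0$ are therefore collinear and not both zero. The linear parts of $\psi_y(h)$ and $\psi_z(h)$ agree up to sign by Lemma \ref{lem:Affine}(1), so the same is true of $\tau_y(\gam)$ and $\tau_z(\gam)$. Since $J$ has no eigenvector, $\tau_y(\gam) + J\tau_z(\gam) \neq 0$.
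\end{proof}

The results of this section are summarized as follows.

\begin{prop}\label{prop:Summary}
The lattice $\Gam_3$ has one cusp and $e(\Gam_3) = -90$. The homomorphisms $\eta : \Gam_3 \to \bbZ^2$ and $\sig = (\sig_2, \sig_3) : \Gam_3 \to (\bbZ/6)^2$ satisfy the hypotheses of Lemma \ref{lem:Twist}.
\end{prop}

\begin{proof}
The Euler characteristic is $-\frac{20}{9} \cdot \frac{24 \cdot 27}{16} = -90$. Lemma \ref{lem:Gam3} gives the single cusp and $\eta(P_3) = \bbZ^2$. The map $\sig_2$ vanishes on $P < \Gam_0$, and $\sig_3$ vanishes on $P_2$ by \S\ref{ssec:Affine}. Hypothesis (2) is Lemmas \ref{lem:Two} and \ref{lem:Three}.
\end{proof}

\section{The proof of Theorem \ref{thm:Tech}}\label{sec:Proof}

Only the structure of the cusp remains to be determined.

\begin{lem}\label{lem:Unipotent}
The group $P_3$ is unipotent.
\end{lem}

\begin{proof}
Lift $P$ to $\mathrm{U}(3,1)$ so that it fixes a null vector $q$. It suffices to show that $P_3$ acts trivially on $q^\perp/\bbC q \cong \bbC^2$.

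The group $\PB_3$ is generated by meridians of the planes $t_1 = t_2$, $t_1 = t_3$, and $t_2 = t_3$. These and the $s_j$ are complex reflections with a common multiplier, say $\om$. Each of the first three commutes with each $s_j$ and has a different mirror, so their polar vectors are orthogonal. In a suitable basis of $\bbC^2$, the first three therefore act as $\diag(\om, 1)$ and the $s_j$ act as $\diag(1, \om)$.

The composition of $\lam_y$ with $\SL_2(\bbZ)/\calN \to \SL_2(\bbF_3)^{\mathrm{ab}} \cong \bbZ/3$ takes one nonzero value on the first three generators and vanishes on the $s_j$. The sum $\chi_1 + \chi_2 + \chi_3$ is associated with $f_1f_2f_3 = \ell_1^3/\ell_2\ell_3\ell_4$, so it vanishes on the first three generators, and it equals $2$ on each $s_j$ by \eqref{eq:chi}. These two homomorphisms thus determine the action of $P$ on $\bbC^2$. Both vanish on $P_3$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:Tech} and \ref{thm:Main}]
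By Proposition \ref{prop:Summary} and Lemma \ref{lem:Twist}, $\Gam_3$ has a torsion-free subgroup $\Lam_d$ of index $36d$ with one cusp. Its cusp group is unipotent by Lemma \ref{lem:Unipotent}. Its Euler characteristic is $-3240d$, so its covolume is $\frac{8\pi^3}{3} \cdot 3240d = 8640\pi^3 d$.
\end{proof}

\section{Complex dimension two}\label{sec:Surfaces}

This section uses two Deligne--Mostow lattices, introduced in \S\ref{ssec:TwoLattices}. Theorem \ref{thm:Surfaces}(2) is proved in \S\ref{ssec:Nonarith}, Theorem \ref{thm:Bound} in \S\ref{ssec:BoundProof}, and Theorem \ref{thm:Surfaces}(1) in \S\ref{ssec:Volumes}. The notation of \S\ref{sec:Construction} is no longer in force.

\subsection{Two orbifolds with one cusp}\label{ssec:TwoLattices}

Fix three points $p_j = \om^j$ of weight $\frac13$, where $j \in \bbZ/3$, and let $x, y$ be two more points with weights $(\frac{7}{12}, \frac{5}{12})$ or $(\frac12, \frac12)$. In both cases $\Qst$ is the blowup of $\bbP^1 \times \bbP^1$ at the points $(p_j, p_j)$, minus the proper transform of the diagonal.

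Let $a_j, b_j, c_j, m$ be meridians of $x = p_j$, of $y = p_j$, of the exceptional curves, and of the diagonal. They generate $H_1(Q, \bbZ)$, with defining relations
\begin{equation}\label{eq:H1}
c_j = a_j + b_j + m, \qquad \sum a_j + m = 0, \qquad \sum b_j + m = 0.
\end{equation}
In $\Gam_\mu$ the $c_j$ have order $3$, and $a_j, b_j$ have orders $(k,l) = (12,4)$ or $(6,6)$, respectively. The branch divisor has normal crossings. With suitable commuting choices of meridians, every torsion element is therefore conjugate into one of the groups
\begin{equation}\label{eq:Local}
\langle a_i \rangle \times \langle b_j \rangle \ \ (i \neq j), \qquad \langle a_j \rangle \times \langle c_j \rangle, \qquad \langle b_j \rangle \times \langle c_j \rangle.
\end{equation}
The open stratum has Euler characteristic $2$, and each of the nine branch curves has three special points. Hence
\[
e(\Gam_\mu) = 1 - \frac{2}{k} - \frac{2}{l} + \frac{6}{kl},
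\]
which is $\frac{11}{24}$ in the first case and $\frac12$ in the second. There is one cusp. Its group $P$ is the image of the pure braid group $\PB_3$ on the $p_j$, so it is generated by the $c_j$ and contains $m$.

\subsection{Nonarithmetic examples}\label{ssec:Nonarith}

\begin{proof}[Proof of Theorem \ref{thm:Surfaces}(2)]
Use the weights $(\frac13,\frac13,\frac13,\frac{7}{12},\frac{5}{12})$, for which $\Gam_\mu$ is nonarithmetic \cite[\S\S 12, 14]{DM}. View $\pi_1(Q)$ as a subgroup of $\Br_4/Z$, with $y$ as the fifth point. The $a_j$ and $c_j$ are conjugate to $\beta_1^2$ and have orders divisible by three in $\Gam_\mu$. The $b_j$ are conjugate to $(\beta_1\beta_2)^3$ and have even order. So $\psi$, and $\lam$ modulo $\calN$, descend to $\Gam_\mu$.

By Lemma \ref{lem:Braid}(4), $\lam(P) = \lam(\Gam_\mu) = \Del(2)/\calN$. Thus $\Gam' = \lam^{-1}(\Del(6)/\calN)$ has index $24$ and one cusp, and $\lam$ restricts to a map $\eta : \Gam' \to \bbZ^2$ that is onto on the cusp group. Also, $\psi$ restricts to a map $\tau : \Gam' \to \bbF_3^2$ that vanishes on the cusp group.

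By \eqref{eq:Local}, an element of order three is conjugate to $a_j^{4i} c_j^{i'}$ with $(i,i') \not\equiv (0,0)$ modulo $3$. The commuting pair $(a_j, c_j)$ is conjugate in $\Br_4/Z$ to $(\beta_3^2, \beta_1^2)$, so the image under $\psi$ is conjugate to $S_1^i S_0^{i'} \neq I$. Hence $\tau$ is nonzero on every element of order three in $\Gam'$.

By \eqref{eq:H1} there is a homomorphism $\sig_4 : \Gam_\mu \to \bbZ[\om]/4$ with
\[
\sig_4(a_j) = \om^j, \qquad \sig_4(b_j) = -\om^j, \qquad \sig_4(c_j) = \sig_4(m) = 0.
\]
It vanishes on $P$. Every involution is conjugate to $a_i^6$, $b_j^2$, or $a_i^6 b_j^2$ with $i \neq j$, and $\sig_4$ is nonzero on each of these. Lemma \ref{lem:Twist} now applies to $\Gam'$ with $\sig = (\sig_4, \tau)$ and $F = (\bbZ/12)^2$. The resulting manifold has Euler characteristic $\frac{11}{24} \cdot 24 \cdot 144d = 1584d$, hence volume $4224\pi^2 d$.
\end{proof}

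\subsection{The proof of Theorem \ref{thm:Bound}}\label{ssec:BoundProof}

From now on the weights are $(\frac13,\frac13,\frac13,\frac12,\frac12)$. Let $\chi_x, \chi_y : \Gam_\mu \to \bbZ/3$ be associated with cube roots of $x^3 - 1$ and $y^3 - 1$. Thus $(\chi_x, \chi_y)$ sends $a_j, b_j, c_j$ to $(1,0), (0,1), (1,1)$. Using \eqref{eq:H1}, define $\sig_2 : \Gam_\mu \to \bbZ[\om]/2$ by
\[
\sig_2(a_j) = \sig_2(b_j) = \om^j, \qquad \sig_2(c_j) = \sig_2(m) = 0.
\]
The triple $(\chi_x, \chi_y, \sig_2)$ is injective on each group in \eqref{eq:Local}. On $P$ one has $\chi_x = \chi_y$ and $\sig_2 = 0$.

The lattice $\Gam_A = \ker \chi_x \cap \ker \chi_y$ has a description in the style of Hirzebruch's example \cite{Hirzebruch}. Set $L = \sqrt{-3}\,\bbZ[\om]$ and $A = \bbC/L$. Multiplication by $\om$ on $A$ fixes the points $0, 1, 2$. Identify the quotient with $\bbP^1$ so that $j$ maps to $p_j$. Then $\Gam_A \bs \bbB^2$ is the blowup of $A \times A$, with coordinates $(z,w)$, at the three points $(j,j)$, minus the proper transforms of the three curves $w = \om^i z$. The map from the ball has ramification index two over the curves $z = j$ and $w = j$, and is otherwise unramified.

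Each removed curve has self-intersection $-3$. Thus $P_A = P \cap \Gam_A$ is unipotent with center $\langle m \rangle$ and Euler number $3$. The two projections to $A$ induce homomorphisms $\xi, \eta : \Gam_A \to L$. Each kills $m$ and maps $P_A$ onto $L$.

\begin{prop}\label{prop:36d}
For every $d \ge 1$ there is a torsion-free lattice $\Lam_d < \Gam_\mu$ with $e(\Lam_d) = 18d$ and one cusp. Its cusp group is unipotent, contains $m$, and has Euler number $36d$. Moreover, $\Lam_d$ lifts to $\SU(2,1)$.
\end{prop}

The proof uses the following standard fact; see \cite[Ch.\ 8]{Kollar}. A torsion-free lattice $\Lam < \PU(2,1)$ lifts to $\SU(2,1)$ if and only if the canonical bundle of $\Lam \bs \bbB^2$ has a cube root. The reason is that the canonical bundle of the ball is the cube of the tautological bundle, equivariantly for $\SU(2,1)$.

\begin{proof}
The lattice $\ker \chi_y$ has Euler characteristic $\frac32$ and one cusp, with cusp group $P_A$. It acts on $A \times A$ by rotating the first factor, so $\eta$ extends to it. Apply Lemma \ref{lem:Twist} with $\sig = (\sig_2, \chi_x)$ and $F = \bbZ/2 \times \bbZ/6$. This gives a subgroup $\Lam_d$ of index $12d$ with all the stated properties except the last.

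Consider the meromorphic form
\[
\Theta = \big((x^3 - 1)(y^3 - 1)\big)^{2/3}\, \frac{dx \wedge dy}{(x - y)^4}
\]
on the ball. On $\Qst$ it has order $\frac23$ along $x = p_j$ and $y = p_j$, order $-\frac53$ along the exceptional curves, and no other zeros or poles. Ramification of index $k$ turns order $o$ into $ko + k - 1$, so its orders on the ball are $9$ and $-3$. Its divisor is thus three times an invariant divisor.

The form transforms by the character $\om^{2(\chi_x + \chi_y)}$. On $\Lam_d$ the map $\chi_y$ vanishes and $\chi_x$ factors through the free abelian group $\eta(\Lam_d)$, so this character has a cube root. Hence the canonical bundle of $\Lam_d \bs \bbB^2$ has a cube root.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Bound}]
By \eqref{eq:H1} there is a homomorphism $\nu : \Gam_\mu \to \bbZ/3$ with $\nu(m) = 1$, with $\nu(a_0) = \nu(b_0) = -1$, and with $\nu(a_j) = \nu(b_j) = 0$ for $j \neq 0$. Since $m \in \Lam_d$, the subgroup $\Lam_d \cap \ker \nu$ has index three and one cusp. Its Euler number is $36d \cdot 3/3^2 = 12d$, and it lifts to $\SU(2,1)$ because $\Lam_d$ does.

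Conversely, suppose that $M = \Lam \bs \bbB^2$ has one cusp, whose cross-section is the nilmanifold of Euler number $n$, and that $\Lam$ lifts. The cusp group is nilpotent, hence unipotent. Let $X = M \cup E$ be the smooth toroidal compactification. As in \cite[Lem.\ 2.1]{DS}, proportionality, adjunction, and Noether's formula give
\[
(K_X + E)^2 = 3e(\Lam), \qquad (K_X + E) \cdot E = 0, \qquad n = 4e(\Lam) - 12\chi(\calO_X).
\]
In particular $4$ divides $n$. Consider the exact sequence in integral cohomology
\[
H^0(E) \to H^2(X) \to H^2(M) \to H^1(E).
\]
The Chern class of a cube root of $K_M$ has image in $H^1(E)$ killed by $3$. This group is torsion-free, so the class extends to some $\ell \in H^2(X)$, and $K_X + E = 3\ell + kE$ for an integer $k$. Intersecting with $E$ gives $kn = 3\, \ell \cdot E$. If $3 \nmid n$, then $3 \mid k$, so $9$ divides $(K_X + E)^2 = 3e(\Lam)$. But then $3$ divides $e(\Lam)$ and hence $n$, a contradiction.
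\end{proof}

\subsection{Further volumes}\label{ssec:Volumes}

\begin{proof}[Proof of Theorem \ref{thm:Surfaces}(1)]
The goal is a one-cusped manifold of Euler characteristic $6d$. Proposition \ref{prop:36d} provides one when $3$ divides $d$, so it remains to treat $d = 2^j d'$ with $d'$ odd and $j \neq 1$.

The automorphism $g(z,w) = (\om z + 1, w + 1)$ of $A \times A$ has order three and acts freely. It preserves the branch divisor and cyclically permutes the three removed curves. The lifts of its powers form a lattice $\Gam_B > \Gam_A$ with $e(\Gam_B) = \frac32$ and one cusp, whose group is $P_A$. All torsion in $\Gam_B$ lies in $\Gam_A$ and is detected by $\sig_2$. Conjugation by a lift of $g$ multiplies $\xi$ by $\om$. It also multiplies $\sig_2$ by $\om$, since $g$ covers the automorphism of $\Qst$ that sends $p_i$ to $p_{i+1}$.

For $k \ge 1$, define
\[
\phi = \frac{\xi}{\sqrt{-3}} + 2^{k-1}\sig_2 : \Gam_A \to \bbZ[\om]/2^k.
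\]
This map is onto on $P_A$ and nonzero on every nontrivial torsion element. Its kernel is normal in $\Gam_B$, with quotient of order $3 \cdot 4^k$. Let $\Lam$ be the preimage of a Sylow $3$-subgroup. Then $\Lam \cap \Gam_A = \ker \phi$, so $\Lam$ is torsion-free, and $P_A$ is transitive on $\Gam_B/\Lam$. Hence $\Lam$ has one cusp and $e(\Lam) = 6 \cdot 4^{k-1}$. This realizes $d = 2^j$ for even $j$.

Now let $k \ge 2$. Then $\ker \phi$ lies in $\xi^{-1}(2L)$, the lattice associated with the cover $A' \times A$, where $A' = \bbC/2L$. The function $(x - y)/(y^3 - 1)$ has odd order exactly along the boundary curves, the curves $w = i$ for $i = 0,1,2$, and the curves over $x = \infty$. The preimage of $x = \infty$ in $A'$ has degree $12$, so it is linearly equivalent to twice a divisor. Multiplying by a suitable function on $A'$ therefore makes the order over $x = \infty$ even without changing any other parity. The product has a square root on the ball. This gives a homomorphism $\xi^{-1}(2L) \to \bbZ/2$ that is nonzero on the meridian of every boundary curve.

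Compose it with the transfer from $\Lam$ to the abelianization of its normal subgroup $\ker \phi$ of index three. The result is a homomorphism $\Lam \to \bbZ/2$ that sends $m$ to the sum of the values on three conjugates of $m$, which is $1$. Its kernel has one cusp and Euler characteristic $12 \cdot 4^{k-1}$. This realizes $d = 2^j$ for odd $j \ge 3$.

Finally, $\eta$ extends to a homomorphism $\Gam_B \to \bbZ[\om]$, since $g$ translates the second coordinate. For each lattice just constructed, the cusp group has image $2^k L$. Taking the coefficient of $\om$ modulo $d'$ is onto on $2^k L$, because $\sqrt{-3} = 1 + 2\om$ and $d'$ is odd. The associated cyclic cover of degree $d'$ has one cusp and Euler characteristic $6 \cdot 2^j d'$.
\end{proof}

\end{document}
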